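\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newenvironment{thm}{\subsection{}{\textbf{Theorem.}}\em}{}
\newenvironment{prop}{\subsection{}{\textbf{Proposition.}}\em}{}
\newenvironment{lem}{\subsection{}{\textbf{Lemma.}}\em}{}
\newenvironment{defn}{\subsection{}{\textbf{Definition.}}\em}{\smallskip}
\newenvironment{ques}{\subsection{}{\textbf{Question.}}}{\smallskip}
\newenvironment{pf}{\par\smallskip\noindent{\textbf{Proof.}}}{\hfill$\Box$\par\smallskip}

\newcommand\hilb{\mathcal H}
\newcommand\bofh{\mathcal B(\mathcal H)}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}
\newcommand\bbC{\mathbb C}
\newcommand\bbR{\mathbb R}
\newcommand\bbZ{\mathbb Z}
\newcommand\dbar{\overline\partial}
\newcommand\ran{\operatorname{ran}}
\newcommand\re{\operatorname{Re}}

\begin{document}
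\title{Pure hyponormal operators have cyclic adjoints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A bounded operator $T$ on a complex, separable Hilbert space is hyponormal if $T^*T\ge TT^*$, and it is pure if it has no normal direct summand. We study a question of Deddens and Wogen: must the adjoint of a pure hyponormal operator have a cyclic vector? We show that the answer is yes, and that the cyclic vectors form a dense $G_\delta$ set. The proof is based on a Sylvester equation whose right-hand side has rank one. We also compute the multiplicity of $T^*$ for every $M$-hyponormal or $p$-hyponormal operator $T$. Finally, if $T$ is pure and the negative part of $T^*T-TT^*$ has rank $k$, then $T^*$ has multiplicity at most $k+1$, and this bound is attained.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{} \label{sec1.01}
Throughout, $\hilb$ is a complex, separable Hilbert space and $\bofh$ is the algebra of bounded operators on it. A set $E\subseteq\hilb$ \textbf{generates} $\hilb$ under $A\in\bofh$ if the vectors $A^nx$, with $n\ge0$ and $x\in E$, span a dense subspace. The \textbf{multiplicity} $\mu(A)$ is the least cardinality of such a set. A vector which generates $\hilb$ on its own is \textbf{cyclic} for $A$.

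We write $[T^*,T]:=T^*T-TT^*$, and we call $T$ \textbf{hyponormal} if $[T^*,T]\ge0$. An operator is \textbf{pure} if it has no non-zero reducing subspace on which it is normal. Every operator decomposes uniquely as $N\oplus T_0$, with $N$ normal and $T_0$ pure, and $N$ is called its \textbf{normal part}.

The unilateral shift of infinite multiplicity is very far from being cyclic, and yet its adjoint is cyclic. In the 1970s, Deddens and Wogen asked whether this is a general phenomenon (see \cite{Wog1978,CR1978,Fel1999}): \emph{does every pure subnormal operator, or even every pure hyponormal operator, have a cyclic adjoint?} Clancey and Rogers~\cite{CR1978} obtained a positive answer for hyponormal operators whose approximate point spectrum has zero area. The subnormal case was settled by Feldman.

\begin{thm} \label{thm1.02}~\cite{Fel1999}
The adjoint of a pure subnormal operator is cyclic.
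\end{thm}

\subsection{} \label{sec1.03}
Feldman's argument depends on the normal extension, and to our knowledge the hyponormal case has remained open. Our main result (Theorem~\ref{thm2.08} below) settles it: if $T$ is pure and hyponormal, then the cyclic vectors of $T^*$ form a dense $G_\delta$ set. Nothing is assumed about the spectrum of $T$ or about the size of $[T^*,T]$.

The method applies to two larger classes. Recall that $T$ is \textbf{$M$-hyponormal} if
\[
\|(T-z)^*x\|\le M\|(T-z)x\| \qquad \mbox{for all } z\in\bbC,\ x\in\hilb,
\]
and that $T$ is \textbf{$p$-hyponormal}, where $0<p\le1$, if $(T^*T)^p\ge(TT^*)^p$. Hyponormality is the case $M=1$ of the first condition and the case $p=1$ of the second. For $T$ in either class we prove that
\[
\mu(T^*)=\max(1,m),
\]
where $m$ is the spectral multiplicity of the normal part of $T$ (Theorem~\ref{thm3.04}). This fails if the constant $M$ is allowed to depend on $z$ (Proposition~\ref{prop3.06}). We then allow $[T^*,T]$ to have $k$ negative eigenvalues, and obtain the sharp bound $\mu(T^*)\le k+1$ for pure $T$ (Theorem~\ref{thm4.02} and Proposition~\ref{prop4.03}).

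\subsection{} \label{sec1.04}
Our Lemma~\ref{lem2.03} resembles a device of Marcoux, Radjavi and Zhang~\cite{MRZ2019}. To construct a normal matrix $A\oplus B$ with an off-diagonal corner of rank one, they choose a matrix $W$ for which $AW-WB$ has rank one, and pass to its graph. For diagonal $A$ and $B$, the columns of $W$ are multiples of the Cauchy vectors $(A-\beta)^{-1}u$, where $\beta$ runs through the eigenvalues of $B$. We solve the same equation with $A=T^*$, and with $B$ equal to multiplication by $z$ on $L^2$ of a disc, so that there is one column for every point of the disc. The solution is then a Hilbert--Schmidt operator.

Several other ingredients are known. The bounded solutions of $(T^*-z)f(z)=u$ which serve as our columns go back to Putnam~\cite{Put1973}. Lemma~\ref{lem2.07} is in substance part of the theory which grew from his work (see \cite{SW1976,CR1978,Cla1979}). The use of $\dbar$ to turn such solutions into a smooth functional calculus is in the spirit of Putinar's model~\cite{Put1984}. Combining vectors with separated local spectra and Baire's theorem is a familiar technique in linear dynamics; for adjoints of hyponormal operators, see~\cite{FMM2002}.

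The new step is Lemma~\ref{lem2.04}. There we apply Plancherel's theorem to the kernel of $W$, and conclude that a vector can be approximated by vectors living on thin parallel stripes. Two arbitrary vectors can therefore be given disjoint spectral supports by small perturbations.

\section{The pure case}

\subsection{} \label{sec2.01}
We first prove a criterion for cyclicity, Theorem~\ref{thm2.05}, in which hyponormality plays no part. We denote area measure on $\bbC$ by $da$, and we write $\dbar=\partial/\partial\overline z$. Given $A\in\bofh$, we fix an open disc $\Omega$ containing $\sigma(A)$, and a function $\chi\in C_c^\infty(\Omega)$ which equals $1$ on a neighbourhood of $\sigma(A)$. The operator of multiplication by $z$ on $L^2(\Omega,da)$ is denoted by $B$.

\begin{defn} \label{defn2.02}
Let $A\in\bofh$ and $u\in\hilb$.
\begin{enumerate}
\item[(a)] A \textbf{Cauchy kernel} for $u$ is a measurable, locally square-integrable function $f:\bbC\to\hilb$ such that $(A-z)f(z)=u$ for almost every $z$. The vectors which admit a Cauchy kernel form a linear manifold, denoted by $\cL(A)$.
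\item[(b)] The vector $u$ is \textbf{carried} by a compact set $K\subseteq\bbC$ if there is a constant $C$ such that $\|p(A)u\|\le C\sup_K|p|$ for all polynomials $p$.
\end{enumerate}
\end{defn}

If $u$ is carried by $K$, and if polynomials $p_n$ converge uniformly on $K$ to a constant $c$, then $p_n(A)u\to cu$. To see this, apply (b) to $p_n-c$.

\begin{lem} \label{lem2.03}
Let $f$ be a Cauchy kernel for $u$, and define $W:L^2(\Omega,da)\to\hilb$ by
\[
Wg:=\frac1\pi\int_\Omega g(z)f(z)\,da(z).
\]
Then $W$ is a Hilbert--Schmidt operator, and
\begin{equation} \label{eq:syl}
(AW-WB)g=\Big(\frac1\pi\int_\Omega g\,da\Big)\,u \qquad \mbox{for all } g\in L^2(\Omega,da).
\end{equation}
Moreover, $W(\dbar\chi)=u$, and for each $\varphi\in C_c^\infty(\Omega)$ the vector $W(\dbar\varphi)$ is carried by the support of $\varphi$.
\end{lem}

\begin{pf}
The square of the Hilbert--Schmidt norm of $W$ is $\pi^{-2}\int_\Omega\|f\|^2\,da<\infty$. Equation~\eqref{eq:syl} is obtained by integrating the identity $(A-z)f(z)=u$ against $g$.

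Let $\varphi\in C_c^\infty(\Omega)$ and $n\ge0$. The function $z^n\dbar\varphi=\dbar(z^n\varphi)$ has integral zero, so the right-hand side of \eqref{eq:syl} vanishes on it. By induction, $A^nW(\dbar\varphi)=W(z^n\dbar\varphi)$. Hence, for every polynomial $p$,
\[
\|p(A)W(\dbar\varphi)\|=\|W(p\,\dbar\varphi)\|\le\|W\|\,\|\dbar\varphi\|_2\,\sup_{\operatorname{supp}\varphi}|p|.
\]

Finally, the support of $\dbar\chi$ misses $\sigma(A)$, and so $f(z)=(A-z)^{-1}u$ almost everywhere on it. By the Cauchy--Pompeiu formula,
\[
\frac1\pi\int_\Omega\frac{\dbar\chi(z)}{w-z}\,da(z)=\chi(w)=1
\]
for $w$ near $\sigma(A)$. The Riesz--Dunford calculus now gives $W(\dbar\chi)=u$.
\end{pf}

For $0\ne\lambda\in\bbC$, $s\in\bbR$ and $0<\tau<1$, consider the system of parallel stripes
\[
K(\lambda,s,\tau):=\{z\in\overline\Omega:\ \re(\overline\lambda z)\in[s,s+\tau]+\bbZ\}.
\]
This is a finite union of pairwise disjoint, compact, convex sets.

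\begin{lem} \label{lem2.04}
Let $u,v\in\cL(A)$, $0<\tau<1$ and $\delta>0$. Then there exists $\lambda\ne0$ such that, for every $s\in\bbR$, each of $u$ and $v$ lies at distance less than $\delta$ from a vector carried by $K(\lambda,s,\tau)$.
\end{lem}

\begin{pf}
Let $f$ be a Cauchy kernel for $u$, let $W$ be as in Lemma~\ref{lem2.03}, and write $\Phi(\varphi):=W(\dbar\varphi)$. For $\lambda\in\bbC$, put
\[
e_\lambda(z):=\exp\big(2\pi i\re(\overline\lambda z)\big), \qquad\mbox{so that}\qquad \dbar e_\lambda=\pi i\lambda\,e_\lambda.
\]
For a function $G$ of $\lambda$, with scalar or vector values, we denote its quadratic mean over an annulus by
\[
[G]_R:=\Big(\frac1{3\pi R^2}\int_{R\le|\lambda|\le2R}\|G(\lambda)\|^2\,da(\lambda)\Big)^{1/2}.
\]

\smallskip\noindent\textsc{Step One}: \emph{the vector $V(\lambda):=\Phi(\chi e_\lambda)$ is small on average.}

The functions $F_0:=\chi f$ and $F_1:=(\dbar\chi)f$ have compact support and belong to $L^2(\bbC;\hilb)$. Writing $\widehat F(\lambda):=\int e_\lambda F\,da$ for the Fourier transform, we have
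\[
V(\lambda)=\frac1\pi\int\big(e_\lambda\dbar\chi+\pi i\lambda\,e_\lambda\chi\big)f\,da=\frac1\pi\widehat{F_1}(\lambda)+i\lambda\,\widehat{F_0}(\lambda).
\]
Plancherel's theorem holds for $\hilb$-valued functions, as one sees by expanding in an orthonormal basis. Since $|\lambda|\le2R$ on the annulus and $8<3\pi$, it follows that
\[
[V]_R^2\le\frac{\|F_1\|_2^2}{R^2}+\int_{|\lambda|\ge R}\|\widehat{F_0}(\lambda)\|^2\,da(\lambda)=:\omega(R)^2.
\]
Because $\widehat{F_0}$ is square-integrable, $\omega(R)$ decreases to $0$ as $R\to\infty$.

\smallskip\noindent\textsc{Step Two}: \emph{passing from exponentials to stripes.}

Fix a smooth, $1$-periodic function $\psi$ on $\bbR$ which vanishes off $[0,\tau]+\bbZ$ and has mean $1$. Write $\psi(t)=\sum_{k\in\bbZ}c_ke^{2\pi ikt}$. Then $c_0=1$, and $(c_k)$ decreases rapidly. Set
\[
\varphi_{\lambda,s}(z):=\chi(z)\,\psi\big(\re(\overline\lambda z)-s\big)=\sum_{k\in\bbZ}c_ke^{-2\pi iks}\,\chi(z)e_{k\lambda}(z).
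\]
The support of $\varphi_{\lambda,s}$ lies in $K(\lambda,s,\tau)$, so by Lemma~\ref{lem2.03} this set carries $\Phi(\varphi_{\lambda,s})$. The series converges uniformly together with its first derivatives, and $\Phi(\chi)=u$. Therefore
\[
\|\Phi(\varphi_{\lambda,s})-u\|\le\sum_{k\ne0}|c_k|\,\|V(k\lambda)\|=:\Theta_u(\lambda),
\]
and this bound does not involve $s$.

By a change of variable, the quadratic mean of $V(k\lambda)$ over $R\le|\lambda|\le2R$ equals $[V]_{|k|R}$. This is at most $\omega(R)$ for $k\ne0$. Minkowski's inequality now yields
\[
[\Theta_u]_R\le\omega(R)\sum_{k\ne0}|c_k|\longrightarrow0 \qquad \mbox{as } R\to\infty.
\]
The same construction applied to $v$ produces a function $\Theta_v$ with $[\Theta_v]_R\to0$. For large $R$ we have $[\Theta_u+\Theta_v]_R<\delta$, and so some $\lambda$ in the annulus satisfies $\Theta_u(\lambda)+\Theta_v(\lambda)<\delta$. This $\lambda$ has the required property.
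\end{pf}

\begin{thm} \label{thm2.05}
Let $A\in\bofh$, and suppose that $\cL(A)$ is dense in $\hilb$. Then the cyclic vectors of $A$ form a dense $G_\delta$ subset of $\hilb$.
\end{thm}

\begin{pf}
Let $(\cV_n)_n$ be a countable base of non-empty open sets for $\hilb$. The set of cyclic vectors is
\[
\bigcap_n\ \bigcup_p\ p(A)^{-1}(\cV_n),
\]
where $p$ ranges over all polynomials, and each of the unions is open. By Baire's theorem it is enough to prove the following statement:
\begin{equation} \label{eq:trans}
\begin{minipage}{0.8\textwidth}
if $\cU$ and $\cV$ are non-empty open sets, then $p(A)x\in\cV$ for some $x\in\cU$ and some polynomial $p$.
\end{minipage}
\end{equation}

Choose $u\in\cU\cap\cL(A)$ and $v\in\cV\cap\cL(A)$. Lemma~\ref{lem2.04}, with $\tau=\frac14$, provides $\lambda\ne0$ and vectors $u'\in\cU$ and $v'\in\cV$ which are carried, respectively, by the disjoint sets
\[
K_1:=K(\lambda,0,\tfrac14) \qquad\mbox{and}\qquad K_2:=K(\lambda,\tfrac12,\tfrac14).
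\]
Choose $\varepsilon>0$ so small that $x:=u'+\varepsilon v'\in\cU$.

Being a finite union of pairwise disjoint, compact, convex sets, $K_1\cup K_2$ has connected complement. By Runge's theorem there are polynomials $p_n$ which converge uniformly to $0$ on $K_1$ and to $1/\varepsilon$ on $K_2$. Then $p_n(A)x\to v'$, and thus $p_n(A)x\in\cV$ for large $n$.
\end{pf}

\subsection{} \label{sec2.06}
The exponent $2$ in Definition~\ref{defn2.02} cannot be lowered. If $A=0$ on $\bbC^2$, then $f(z)=-u/z$ solves $(A-z)f(z)=u$ and belongs locally to $L^q$ for every $q<2$, but $A$ is not cyclic.

It remains to verify the hypothesis of Theorem~\ref{thm2.05} for the operators that interest us. We shall use Douglas's lemma~\cite{Dou1966}: if $XX^*\le M^2YY^*$, then $X=YZ$ for some operator $Z$ with $\|Z\|\le M$.

\begin{lem} \label{lem2.07}
If $T\in\bofh$ is pure and $M$-hyponormal, then $\cL(T^*)$ is dense in $\hilb$.
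\end{lem}

\begin{pf}
Write $T_z:=T-\overline z$, so that $T_z^*=T^*-z$, and put $D:=[T^*,T]$. Note that $D=[T_z^*,T_z]$ for every $z$.

By hypothesis $T_zT_z^*\le M^2T_z^*T_z$, and so $T_z=T_z^*Z_z$ with $\|Z_z\|\le M$. To make a measurable choice, set
\[
C_n(z):=T_z\big(T_z^*T_z+\tfrac1n\big)^{-1}T_z=T_z\big(T_z^*T_z+\tfrac1n\big)^{-1}T_z^*\,Z_z.
\]
The first expression shows that $C_n$ is norm continuous in $z$. The second shows that $C_n(z)$ converges strongly to $C(z):=Q_zZ_z$, where $Q_z$ is the projection onto $\overline{\ran}\,T_z$. Thus
\[
\|C(z)\|\le M \qquad\mbox{and}\qquad T_z^*C(z)=T_z,
\]
and $z\mapsto C(z)f(z)$ is measurable whenever $f$ is.

Now let $E(z):=T_z-C(z)T_z^*$. This function is locally bounded, and
\[
(T^*-z)E(z)=T_z^*T_z-T_zT_z^*=D.
\]
Hence $z\mapsto E(z)x$ is a Cauchy kernel for $Dx$, and so $\ran D\subseteq\cL(T^*)$.

Next, suppose that $f$ is a Cauchy kernel for $u$. Then $T^*f$ is a Cauchy kernel for $T^*u$. Furthermore,
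\[
Tu=T(T^*-z)f(z)=(T^*-z)Tf(z)-Df(z)=(T^*-z)\big(T-E(z)\big)f(z)
\]
almost everywhere, so that $Tu\in\cL(T^*)$ as well.

It follows that the closure of $\cL(T^*)$ reduces $T$ and contains $\ran D$. Its orthogonal complement is a reducing subspace contained in $\ker D$, and $T$ is normal there. Since $T$ is pure, this complement is $\{0\}$.
\end{pf}

Theorem~\ref{thm2.05} and Lemma~\ref{lem2.07} together answer the question of Deddens and Wogen.

\begin{thm} \label{thm2.08}
Let $T\in\bofh$ be a pure hyponormal operator or, more generally, a pure $M$-hyponormal operator. Then $T^*$ is cyclic, and its cyclic vectors form a dense $G_\delta$ subset of $\hilb$.
\end{thm}

\subsection{} \label{sec2.09}
By Baire's theorem, the adjoints of any countable family of pure hyponormal operators on $\hilb$ have a dense set of common cyclic vectors. Also, purity and hyponormality pass to bounded direct sums. Thus $T^*\oplus T^*\oplus\cdots$ is cyclic whenever $T$ is pure and hyponormal.

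\section{Normal summands and weaker forms of hyponormality}

\subsection{} \label{sec3.01}
Our aim in this section is to determine $\mu(T^*)$ without assuming that $T$ is pure. Recall that a normal operator is \textbf{$*$-cyclic} if it is unitarily equivalent to multiplication by $z$ on $L^2(\nu)$, for a finite, compactly supported measure $\nu$. The \textbf{spectral multiplicity} of a normal operator is the least number of $*$-cyclic operators of which it is the direct sum. We take it to be $0$ on the zero space.

Lemma~\ref{lem2.04} lets us translate the stripes freely. We use this freedom to make them miss most of $\nu$.

\begin{thm} \label{thm3.02}
Let $N$ be a $*$-cyclic normal operator, and let $A\in\bofh$ be such that $\cL(A)$ is dense in $\hilb$. Then the cyclic vectors of $N\oplus A$ form a dense $G_\delta$ set.
\end{thm}

\begin{pf}
We may suppose that $N$ is multiplication by $z$ on $L^2(\nu)$. As before, it suffices to verify \eqref{eq:trans} for $N\oplus A$. Given non-empty open sets $\cU,\cV\subseteq L^2(\nu)\oplus\hilb$, choose
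\[
g\oplus u\in\cU \qquad\mbox{and}\qquad h\oplus v\in\cV,
\]
where $g,h\in C_c(\bbC)$ and $u,v\in\cL(A)$. Choose $\delta>0$ so that the open balls of radius $3\delta$ about these two vectors lie in $\cU$ and $\cV$ respectively.

Let $d\rho:=(|g|^2+|h|^2)\,d\nu$, and fix an integer $n\ge1$ with $\rho(\bbC)<n\delta^2$. Apply Lemma~\ref{lem2.04} with $\tau:=1/(6n)$ to obtain $\lambda$. The closed sets
\[
Z_j:=\big\{z\in\bbC:\ \re(\overline\lambda z)\in[\tfrac jn,\tfrac jn+3\tau]+\bbZ\big\},\qquad 0\le j<n,
\]
are pairwise disjoint, and so $\rho(Z_j)<\delta^2$ for some $j$. Fix this $j$, and put
\[
K_1:=K(\lambda,\tfrac jn,\tau),\qquad K_2:=K(\lambda,\tfrac jn+2\tau,\tau).
\]
These are disjoint subsets of $Z_j$. The lemma supplies vectors $u'$ carried by $K_1$ and $v'$ carried by $K_2$, with $\|u'-u\|<\delta$ and $\|v'-v\|<\delta$.

The open set $\bbC\setminus Z_j$ can be exhausted, up to a set of arbitrarily small $\nu$-measure, by finitely many pairwise disjoint closed squares of arbitrarily small diameter. Indeed, take a fine grid whose lines are $\nu$-null, keep those squares which meet the support of $\nu$ and miss $Z_j$, and shrink them slightly. Since $g$ and $h$ are bounded and uniformly continuous, we can therefore find such squares $Q_1,\dots,Q_r$ and functions
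\[
g_0=\sum_{i=1}^ra_i1_{Q_i},\qquad h_0=\sum_{i=1}^rb_i1_{Q_i}
\]
such that $\|g-g_0\|<2\delta$ and $\|h-h_0\|<2\delta$ in $L^2(\nu)$. After a small perturbation we may assume that no $a_i$ is zero. Then $h_0\oplus v'\in\cV$, and $x:=g_0\oplus(u'+\varepsilon v')\in\cU$ for some $\varepsilon>0$.

The set $K_1\cup K_2\cup Q_1\cup\dots\cup Q_r$ is again a finite union of pairwise disjoint, compact, convex sets. By Runge's theorem there are polynomials $p_l$ which converge uniformly to $0$ on $K_1$, to $1/\varepsilon$ on $K_2$, and to $b_i/a_i$ on each $Q_i$. Hence $p_l(N\oplus A)x\to h_0\oplus v'$, which proves \eqref{eq:trans}.
\end{pf}

Taking $\hilb=\{0\}$ recovers Bram's theorem~\cite{Bra1955} that every $*$-cyclic normal operator is cyclic.

\smallskip

To treat $p$-hyponormal operators we use the transform introduced by Aluthge~\cite{Alu1990}, together with Furuta's inequality~\cite{Fur1987}. The latter states that if $X\ge Y\ge0$, $r,s\ge0$, $q\ge1$ and $(1+r)q\ge s+r$, then
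\[
(Y^{r/2}X^sY^{r/2})^{1/q}\ge Y^{(s+r)/q} \qquad\mbox{and}\qquad X^{(s+r)/q}\ge(X^{r/2}Y^sX^{r/2})^{1/q}.
\]

\begin{lem} \label{lem3.03}
If $T\in\bofh$ is pure and $p$-hyponormal, then $\cL(T^*)$ is dense in $\hilb$.
\end{lem}

\begin{pf}
By the L\"owner--Heinz inequality we may decrease $p$, so assume that $p\le\frac12$. We have $\ker T\subseteq\ker T^*$. Thus $\ker T$ reduces $T$, and by purity $T$ is injective. In the polar decomposition $T=U|T|$, then, $U$ is an isometry and $|T|^{1/2}$ is injective with dense range. Set $\widetilde T:=|T|^{1/2}U|T|^{1/2}$, and note that
\[
U\widetilde T^*\widetilde TU^*=|T^*|^{1/2}\,|T|\,|T^*|^{1/2},\qquad
\widetilde T\widetilde T^*=|T|^{1/2}\,|T^*|\,|T|^{1/2}.
\]
Furuta's inequality, with $X=|T|^{2p}$, $Y=|T^*|^{2p}$, $r=s=\frac1{2p}$ and $\frac1q=p+\frac12$, now gives Aluthge's inequalities
\begin{equation} \label{eq:alu}
|\widetilde T|^{2p+1}\ge|T|^{2p+1}\ge|\widetilde T^*|^{2p+1}.
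\end{equation}
In particular, $\widetilde T$ is $(p+\frac12)$-hyponormal.

We claim that $\widetilde T$ is pure. Suppose that $\cM$ reduces $\widetilde T$ and that $\widetilde T|_\cM$ is normal, and let $P$ be the projection onto $\cM$. The two outer operators in \eqref{eq:alu} agree on $\cM$, and hence so does the middle one. Consequently $\cM$ reduces $|T|$, and $|T|=|\widetilde T|$ on $\cM$. It follows that
\[
|T|^{1/2}(UP-PU)|T|^{1/2}=\widetilde TP-P\widetilde T=0,
\]
so that $\cM$ reduces $U$, and thus $T$. On $\cM$ the operators $\widetilde T$ and $|T|^{1/2}$ commute, whence
\[
|T|^{1/2}T=\widetilde T|T|^{1/2}=|T|^{1/2}\widetilde T
\]
there. So $T|_\cM=\widetilde T|_\cM$ is normal, and $\cM=\{0\}$. This proves the claim.

Since $T^*|T|^{1/2}=|T|^{1/2}\widetilde T^*$, the operator $|T|^{1/2}$ maps $\cL(\widetilde T^*)$ into $\cL(T^*)$. It has dense range, and so it suffices to prove the lemma for $\widetilde T$. But $\widetilde T$ is pure and $\frac12$-hyponormal. Repeating the argument with $p=\frac12$ reduces us to a pure hyponormal operator, and Lemma~\ref{lem2.07} applies.
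\end{pf}

\begin{thm} \label{thm3.04}
Let $\hilb\ne\{0\}$, let $T\in\bofh$ be $M$-hyponormal or $p$-hyponormal, and let $m$ be the spectral multiplicity of the normal part of $T$. Then
\[
\mu(T^*)=\max(1,m).
\]
If $m\le1$, then the cyclic vectors of $T^*$ form a dense $G_\delta$ set.
\end{thm}

\begin{pf}
Write $T=N\oplus T_0$ with $N$ normal and $T_0$ pure. By Lemma~\ref{lem2.07} or Lemma~\ref{lem3.03}, $\cL(T_0^*)$ is dense. If $m\le1$, then the result follows from Theorem~\ref{thm2.05} or Theorem~\ref{thm3.02}.

Otherwise, write $N^*=N_1\oplus N_2\oplus\cdots$ as a direct sum of $m$ $*$-cyclic operators. By Theorem~\ref{thm3.02}, each of the $m$ summands in
\[
T^*\simeq(N_1\oplus T_0^*)\oplus N_2\oplus\cdots
\]
is cyclic, and so $\mu(T^*)\le m$. Conversely, a generating set for $T^*$ projects onto a generating set for $N^*$. Splitting off in turn the reducing subspaces generated by its members, we express $N^*$ as a direct sum of at most $\mu(T^*)$ $*$-cyclic operators. Thus $m\le\mu(T^*)$.
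\end{pf}

\subsection{} \label{sec3.05}
An operator $T$ is \textbf{dominant}~\cite{SW1976} if for every $z\in\bbC$ there is a constant $M_z$ such that $\|(T-z)^*x\|\le M_z\|(T-z)x\|$ for all $x$. Much of the theory of hyponormal operators extends to this class, but Theorem~\ref{thm2.08} does not. The example rests on a well-known observation, usually attributed to Deddens, about the direct sum of an operator and its transpose.

\begin{prop} \label{prop3.06}
There exists a pure dominant operator whose adjoint is not cyclic.
\end{prop}

\begin{pf}
Define $X$ on $\ell^2(\bbZ)$ by $Xe_n=(1+|n|)^{-1}e_{n+1}$, and let $T:=X^*\oplus X$. The weights tend to $0$ in both directions, so $T$ is quasinilpotent. It is also injective. A normal summand of $T$ would be quasinilpotent, hence zero, and therefore $T$ is pure.

The ratio of two consecutive weights lies between $\frac12$ and $2$, so that $\|T^*x\|\le2\|Tx\|$ for all $x$. For $z\ne0$, the operator $T-z$ is invertible. Thus $T$ is dominant.

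Now let $x\oplus y\ne0$, and let a bar denote coordinatewise conjugation. Since $X$ has a real matrix, $\langle X^nx,\overline y\rangle=\langle X^{*n}y,\overline x\rangle$ for all $n\ge0$. In other words, the non-zero vector $\overline y\oplus(-\overline x)$ is orthogonal to the orbit of $x\oplus y$ under $T^*=X\oplus X^*$.
\end{pf}

\section{Self-commutators with finitely many negative eigenvalues}

\subsection{} \label{sec4.01}
Suppose that $D=\begin{bmatrix}D_1&D_2\\D_3&D_4\end{bmatrix}$ is normal and that $D_3$ has finite rank, as in the examples of~\cite{MRZ2019}. Then
\[
[D_1^*,D_1]=D_2D_2^*-D_3^*D_3,
\]
so that $D_1$ falls short of being hyponormal by an operator of finite rank. We now extend Theorem~\ref{thm2.08} to all pure operators with this property, whether or not they arise as corners of this kind.

\begin{thm} \label{thm4.02}
Let $T\in\bofh$ be pure, and suppose that the negative part of $[T^*,T]$ has rank $k<\infty$. Then $\mu(T^*)\le k+1$.
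\end{thm}

\begin{pf}
Let $\cN$ be the range of the negative part of $[T^*,T]$, and let $\cM$ be the smallest closed $T^*$-invariant subspace containing $\cN$. Then $\cK:=\cM^\perp$ is invariant for $T$. Let $P$ be the projection onto $\cK$, and let $T_1:=T|_\cK$. As operators on $\cK$,
\[
[T_1^*,T_1]=P[T^*,T]P+PT(I-P)T^*P.
\]
The second term on the right is positive. So is the first, because $\cK\subseteq\cN^\perp$. Hence $T_1$ is hyponormal.

Suppose that $\cK_0\subseteq\cK$ reduces $T_1$ and that $T_1|_{\cK_0}$ is normal. For $x\in\cK_0$ we have $\langle[T_1^*,T_1]x,x\rangle=0$, which forces $(I-P)T^*x=0$. Thus $T^*x=T_1^*x\in\cK_0$. It follows that $\cK_0$ reduces $T$ and that $T|_{\cK_0}$ is normal, and so $\cK_0=\{0\}$. This shows that $T_1$ is pure.

By Theorem~\ref{thm2.08}, $T_1^*$ has a cyclic vector $x\in\cK$. The closed $T^*$-invariant subspace generated by $x$ and a basis of $\cN$ contains $\cM$. It therefore contains $PT^{*n}x=T_1^{*n}x$ for all $n\ge0$, and so it is all of $\hilb$.
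\end{pf}

\begin{prop} \label{prop4.03}
For every $k\ge1$ there is a pure operator $T$ such that the negative part of $[T^*,T]$ has rank $k$ and $\mu(T^*)=k+1$.
\end{prop}

\begin{pf}
Let $H^2$ be the Hardy space of the unit circle, and let $H^2_-:=L^2\ominus H^2$. Let $S$ be multiplication by $z$ on $H^2(\bbC^k)$, and let $R$ be the compression of multiplication by $z$ to $H^2_-$, so that $R$ is a backward shift. Define $T$ by $T^*=S\oplus R$. The negative part of $[T^*,T]$ has rank $k$. The smallest reducing subspace containing the range of $[T^*,T]$ is the whole space, and so $T$ is pure.

Suppose that $k$ vectors $F_j\oplus g_j$, $1\le j\le k$, generate the space under $T^*$. Let $F$ be the $k\times k$ matrix function with columns $F_j$, and let $G$ be the row $(g_1,\dots,g_k)$. The $F_j$ generate $H^2(\bbC^k)$ under $S$, so $\det F(0)\ne0$. Thus $\det F$ is a non-zero element of $H^{2/k}$, and $\log|\det F|$ is integrable on the circle. By Cramer's rule, $\log(1+\|GF^{-1}\|)$ is integrable as well.

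Let $\theta_0$ be the outer function with modulus $(1+\|GF^{-1}\|)^{-1}$, and put
\[
\theta:=z\theta_0,\qquad h:=-\theta\,GF^{-1}.
\]
Then $\theta$ and the row $h$ are bounded, and $hF_j+\theta g_j=0$ almost everywhere for each $j$. Consider the bounded functional
\[
\Lambda(F_0\oplus g):=\int_{|z|=1}(hF_0+\theta g)\,|dz|.
\]
It is non-zero, since $\Lambda(0\oplus\overline\theta)>0$. As $\theta\in zH^\infty$, the product of $\theta$ with any function in $H^2$ has integral zero. Therefore
\[
\Lambda\big(T^{*n}(F_j\oplus g_j)\big)=\int_{|z|=1}z^n(hF_j+\theta g_j)\,|dz|=0
\]
for all $n\ge0$ and all $j$, which is a contradiction. Hence $\mu(T^*)>k$, and Theorem~\ref{thm4.02} completes the proof.
\end{pf}

\subsection{} \label{sec4.04}
For a pure subnormal operator, Feldman~\cite{Fel1999} obtains more than cyclicity of the adjoint: he constructs an injective map intertwining the operator with a $*$-cyclic normal operator. Our method does not give this in the hyponormal case. The vectors of Lemma~\ref{lem2.04} are carried by sets of small area, but we have no control over the constants in Definition~\ref{defn2.02}(b) as the stripes become thinner. We therefore leave the following question open.

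\begin{ques} \label{ques4.05}
Let $T$ be a pure hyponormal operator. Must there exist a $*$-cyclic normal operator $N$ and an injective bounded operator $X$ such that $XT=NX$?
\end{ques}

\end{document}
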